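\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\hN}{\tfrac12\mathbb N}
\newcommand{\Fock}{\mathscr F}
\newcommand{\Loc}{\mathcal P}
\newcommand{\Op}{\mathcal O}
\newcommand{\Dom}{\mathcal D}
\newcommand{\Gr}{\mathcal G}
\newcommand{\bt}{\mathbf t}
\newcommand{\sD}{\mathsf D}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\Lead}{\mathrm{Lead}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}

\title{Local fields of the critical Ising model in dimensions five and higher and the free scalar CFT}
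\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conformal field theory (CFT) predicts that the local observables of a critical lattice model have definite scaling dimensions and correspond one-to-one to the local fields of a continuum theory. Adame-Carrillo, Behzad and Kyt\"ol\"a established such a correspondence for the discrete Gaussian free field, using discrete complex analysis.

We establish one for the nearest-neighbour Ising model on $\Z^d$ at its critical point, in every dimension $d\ge5$. Our first main result is that the local observables, graded by the decay rate of their influence on distant spins, form exactly the Fock space of the free massless scalar field. Our second main result is that correlations of local observables, renormalized by their dimensions, converge to those of the CFT with a power-law error. The proof needs neither an exact solution nor a small parameter. It rests on showing that a weak noisy measurement of the spins decouples distant regions while revealing only the macroscopic field.
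\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Lattice models and their operator content}

A conformal field theory consists of a space of local fields, graded by scaling dimension, together with their correlation functions. To say that a critical lattice model is described by a given CFT is therefore to make a claim about all of its local observables. Each observable should behave at large distances like a field of the theory, and each field should arise in this way. The list of these fields is the \emph{operator content} of the model.

A limit theorem for the order parameter says little about this list. It does not exclude further slowly decaying observables, and most fields of the theory are too singular to be random distributions. Moreover, an observable of high dimension is a finely tuned combination in which all lower-order terms cancel. Its correlations lie far below the error term of such a limit theorem.

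The correspondence was conjectured for the planar Ising model in \cite{GHP}, and a Virasoro action on lattice fields was constructed in \cite{HKV}. Adame-Carrillo, Behzad and Kyt\"ol\"a \cite{ABK} proved the correspondence for the discrete Gaussian free field and named the Ising model as a natural next case. These works rely on exact lattice identities. Here we treat the Ising model in dimensions where no exact solution is known.

\subsection{The Ising model and the free scalar field}

Throughout, $d\ge5$ and $\mu$ is the Gibbs measure of the nearest-neighbour Ising model on $\Z^d$ at the critical inverse temperature $\beta_c$. This measure is unique \cite{ADS}. Scaling limits of the spin field are Gaussian \cite{Aiz,Fro}, and the expected CFT is the free massless scalar $\varphi$.

The local fields of this CFT are the Wick polynomials in $\varphi$ and its derivatives, subject to $\Delta\varphi=0$. They form a Fock space
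\[
\Fock=\bigoplus_{D\in\frac12\mathbb N}\Fock_D,\qquad \mathbb N=\{0,1,2,\dots\},
\]
in which $\varphi$ has dimension $(d-2)/2$ and each derivative adds one.

\subsection{Local fields in the lattice model}

Let $\Loc$ be the space of real functions of finitely many spins, and let $F(x)$ denote the translate of $F\in\Loc$ by $x$. Put $B_R=\{x\in\Z^d:|x|<R\}$ and
\[
T_RF=\E\big[F\,\big|\,(\sigma_x)_{x\notin B_R}\big].
\]
This function determines all correlations of $F$ with spins outside $B_R$. We say that $F$ has \emph{dimension at least $D$} if it belongs to
\[
\Loc_D=\big\{F\in\Loc:\ \|T_RF\|_2=O(R^{-D})\text{ as }R\to\infty\big\},
\]
where $\|\cdot\|_p$ is the $L^p$ norm. These spaces form a decreasing filtration of $\Loc_0=\Loc$. Their definition does not refer to a CFT.

\subsection{Main results}

\begin{thm*}[Theorem \ref{thm:A}, informally]
For every $D\in\hN$ there is a canonical isomorphism
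\[
\Loc_D/\Loc_{D+1/2}\cong\Fock_D .
\]
It respects the spin flip and the symmetries of the lattice.
\end{thm*}

The two directions of this correspondence read as follows.
\begin{itemize}
\item For each observable $F$, either $\|T_RF\|_2$ decays faster than every power, or $\|T_RF\|_2\asymp R^{-D}$ for a dimension $D$ of the free theory. In the second case $F$ has a nonzero \emph{leading term} in $\Fock_D$. No other exponents and no logarithmic factors occur.
\item Every homogeneous field is the leading term of an observable, which is unique up to observables of higher dimension. This includes all Wick powers, the stress tensor and the higher-spin currents.
\end{itemize}

\begin{thm*}[Theorem \ref{thm:B}, informally]
Let $F_j\in\Loc_{D_j}$ have leading terms $\Phi_j$. If the mutual distances of $x_1,\dots,x_n$ are of order $R$, then
\[
\E\big[F_1(x_1)\cdots F_n(x_n)\big]=\big\langle\Phi_1(x_1)\cdots\Phi_n(x_n)\big\rangle+O\big(R^{-D_1-\dots-D_n-1/2}\big),
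\]
where the bracket is the CFT correlation function.
\end{thm*}

For example, the spin corresponds to a positive multiple of $\varphi$, and the centred energy density to a positive multiple of $\varphi^2$. The energy--energy correlation is therefore asymptotic to a positive constant times $|x|^{-2(d-2)}$ (Corollary \ref{cor:energy}).

The scope differs from that of \cite{ABK} in two respects. We work in the full space and do not treat boundaries. Also, we do not decide whether an observable whose influence decays faster than every power must be exactly null, that is, satisfy $T_RF=0$ for some $R$. Such observables contribute at no order in either theorem.

\subsection{Organization of the article and outlines of the proofs}

Section \ref{sec:fock} describes the continuum theory. Section \ref{sec:ising} lists the published results on the Ising model that we use.

Section \ref{sec:meas} is the core of the argument. We measure $\sigma_x+\sigma_{x'}$ on each edge $xx'$ of a region, with Gaussian noise. Given the outcome, the spins form an Ising model at a slightly higher temperature in a random external field. An inequality of Ding, Song and Sun \cite{DSS} bounds its covariance by the zero-field covariance, and we deduce that the measurement decouples distant regions. At short distances this bound is nearly attained on average. We use that to show that the conditional covariance varies slowly in space, and then that only finitely many block averages of the measurement matter.

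In Section \ref{sec:filt} these facts identify the limit of the spin field and of the operators $T_R$. An iteration over scales then gives the codimensions of the spaces $\Loc_\gamma$. So far there is no rate of convergence.

The rate comes from the count itself, in Section \ref{sec:main}. For $d>4$, the only odd field of low dimension with the symmetries of the lattice is $\varphi$. This forces the lattice Laplacian of the spin to have dimension larger than $(d+2)/2$, which is a quantitative equation of motion. The errors in the iteration become summable, and Theorem \ref{thm:A} follows. Section \ref{sec:corr} deduces Theorem \ref{thm:B}.

\subsection{Scaling limit results in the literature}

Besides \cite{ABK}, a complete correspondence is known for the fermionic Gaussian free field \cite{AR}. For the planar Ising model, correlations of primary fields converge \cite{CHI}. Universality of energy and spin correlations under weak non-integrable perturbations is the subject of \cite{GGM,OAI}.

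For the Ising model with $d\ge5$, Gaussianity is due to Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro}; for $d=4$ see \cite{ADC}. Duminil-Copin and Panis \cite{DP} determined the two-point function up to constants, and their theorem is an essential input here. See also \cite{Pan} for the near-critical regime. When a small parameter is available, exact asymptotics of particular correlations follow from the lace expansion \cite{Sak} or from renormalization \cite{ST}. We obtain exact asymptotics of the spin correlations along the way, but claim no priority for that. The contribution of this article is the treatment of all local observables.

Several ideas are borrowed. The noisy measurement is Eldan's stochastic localization \cite{Eld,CE}. Bauerschmidt and Dagallier \cite{BD} combined a closely related flow with \cite{DSS} to prove log-Sobolev inequalities. The iteration follows the compactness method of Avellaneda and Lin \cite{AL}, and implements Wegner's description of scaling fields as eigenvectors of a renormalization map \cite{Weg}. Comparing $\Delta\varphi$ with $\varphi^3$ is familiar in physics; see for instance \cite{RT}.

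\section{Preliminaries: the Fock space}\label{sec:fock}

This section defines the fields of the CFT and realizes them as functions of the Gaussian free field. We record two standard properties that will be transferred to the lattice.

\subsection{Fields and correlation functions}

Let $\Gr(z)=c_d|z|^{2-d}$ be the Green function of $-\Delta$ on $\R^d$. Let $\mathcal H_k$ be the space of real harmonic polynomials that are homogeneous of degree $k$. The \emph{Fock space} $\Fock$ is the symmetric algebra over $\bigoplus_{k\ge0}\mathcal H_k$. We write the generator $P\in\mathcal H_k$ as $P(\partial)\varphi$ and give it dimension
\[
\lambda_k=k+\tfrac{d-2}2 .
\]
Dimensions add under products. The spaces $\Fock_D$ are finite-dimensional, and some of them are zero. We write $\Fock_{<\gamma}=\bigoplus_{D<\gamma}\Fock_D$, and $\sD$ for the operator that multiplies $\Fock_D$ by $D$. Fix a Euclidean norm $|\cdot|$ for which the $\Fock_D$ are orthogonal. The spin flip acts by $\varphi\mapsto-\varphi$, and the lattice symmetries fixing the origin act on each $\mathcal H_k$.

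For monomials $\Phi_j$ and distinct points $z_j$, the correlation $\langle\Phi_1(z_1)\cdots\Phi_n(z_n)\rangle$ is a sum over the pairings of all factors in which no pair lies inside one $\Phi_j$. A pair at $z_i,z_j$ contributes $P(\partial_{z_i})P'(\partial_{z_j})\Gr(z_i-z_j)$. The definition is extended multilinearly.

\subsection{Regularized fields}

Let $\varphi$ also denote the Gaussian field with covariance $\Gr$. The rescaled field
\[
\varphi_{z,r}(g)=r^{-(d+2)/2}\varphi\big(g((\cdot-z)/r)\big)
\]
has the same law. Fix a smooth radial $\rho\ge0$ of integral one, supported in $\{|z|<1/16\}$. For $\Phi=\prod_iP_i(\partial)\varphi$ define the Wick product
\[
\Op_\Phi(\varphi)={:}\prod_i\varphi\big(P_i(-\partial)\rho\big){:}\,,
\]
and extend linearly. This is an explicit polynomial in finitely many values $\varphi(g)$, so any linear functional may be substituted for $\varphi$. Replacing $\rho$ by $\rho_L=L^{-d}\rho(\cdot/L)$ in the Wick product gives $\Op_{L^{-\sD}\Phi}(\varphi_{0,L})$. By the mean value property, if $\Phi_j\in\Fock_{D_j}$ and $|z_i-z_j|\ge r$ for $i\neq j$, then
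\begin{equation}\label{eq:cft}
\big\langle\Phi_1(z_1)\cdots\Phi_n(z_n)\big\rangle=\E\prod_jr^{-D_j}\Op_{\Phi_j}(\varphi_{z_j,r}).
\end{equation}

Let $\In_r$ and $\Out_r$ be the $\sigma$-algebras generated by $\varphi$ in $\{|z|<r\}$ and in $\{|z|>r\}$. For $\gamma>0$, let $\gamma^+$ be the least element of $\hN$ larger than $\gamma$.

\begin{lemma}\label{lem:radial}
Let $r\ge1$, and let $\gamma>0$ with $\gamma\notin\hN$.
\begin{enumerate}
\item[(a)] The map $\Phi\mapsto\E[\Op_\Phi|\Out_r]$ is injective.
\item[(b)] For each $f\in L^2(\In_r)$ there is $\Phi\in\Fock_{<\gamma}$ with $|\Phi|\le C_{r,\gamma}\|f\|_2$ such that
\[
\big\|\E[f-\Op_\Phi|\Out_{r'}]\big\|_2\le(r/r')^{\gamma^+}\|f\|_2\qquad\text{for all }r'\ge r .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(P_{km})_m$ be a basis of $\mathcal H_k$ that is orthonormal on the unit sphere. By the expansion of $\Gr$ in spherical harmonics, the processes
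\[
\zeta_{km}(r)=\sqrt{2\lambda_k}\;r^{(d-2)/2}\int_{S^{d-1}}\varphi(r\theta)P_{km}(\theta)\,d\theta
\]
are independent, with covariance $(r/r')^{\lambda_k}$ for $r\le r'$. They are thus Ornstein--Uhlenbeck processes in $\log r$.

For a multi-index $\mathbf n=(n_{km})$, let $\mathrm{He}_{\mathbf n}(r)$ be the normalized product of Hermite polynomials in the $\zeta_{km}(r)$, and let $D(\mathbf n)=\sum n_{km}\lambda_k$. The Markov property and Mehler's formula give
\[
\E[f|\Out_{r'}]=\sum_{\mathbf n}c_{\mathbf n}(r/r')^{D(\mathbf n)}\mathrm{He}_{\mathbf n}(r'),\qquad\sum c_{\mathbf n}^2\le\|f\|_2^2 ,
\]
with $c_{\mathbf n}$ independent of $r'$.

Given $\Out_{r'}$, the mean of $\varphi$ inside the ball is the harmonic extension of its boundary values. Hence $\E[\varphi(P_{km}(-\partial)\rho)|\Out_{r'}]$ is a fixed nonzero multiple of $(r')^{-\lambda_k}\zeta_{km}(r')$. Gaussian conditional expectation commutes with Wick products. So the monomial $\Phi_{\mathbf n}=\prod(P_{km}(\partial)\varphi)^{n_{km}}$ satisfies
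\[
\E[\Op_{\Phi_{\mathbf n}}|\Out_{r'}]=b_{\mathbf n}(r')^{-D(\mathbf n)}\mathrm{He}_{\mathbf n}(r'),\qquad b_{\mathbf n}\ne0 .
\]
This proves (a). For (b), take $\Phi=\sum_{D(\mathbf n)<\gamma}c_{\mathbf n}r^{D(\mathbf n)}b_{\mathbf n}^{-1}\Phi_{\mathbf n}$.
\end{proof}

For a polynomial $U=P(\varphi(g_1),\dots,\varphi(g_n))$ and a test function $f$, put
\[
\mathcal N_fU=\varphi(-\Delta f)\,U-\sum_i\Big(\int fg_i\Big)(\partial_iP)\big(\varphi(g_1),\dots,\varphi(g_n)\big).
\]
By Gaussian integration by parts, $\E[\mathcal N_fU|\Out_r]=0$ when $f$ is supported in $\{|z|<r\}$.

\begin{lemma}\label{lem:eom}
For $L\ge1$, the difference $\Op_\Phi(\varphi)-\Op_{L^{-\sD}\Phi}(\varphi_{0,L})$ equals a finite sum of terms $\mathcal N_fU$, identically in $\varphi$. All test functions in these terms are smooth and supported in $\{|z|<L/16\}$.
\end{lemma}
\begin{proof}
By Newton's theorem, $\rho-\rho_L=-\Delta f_0$ with $f_0$ smooth and supported in that ball. Replace $\rho$ by $\rho_L$ in one factor of the Wick product at a time. Each difference has the form
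\[
{:}\varphi(-\Delta f)\varphi(g_2)\cdots\varphi(g_n){:}\;=\;\mathcal N_f\,{:}\varphi(g_2)\cdots\varphi(g_n){:}\,,\qquad f=P_i(-\partial)f_0 .\qedhere
\]
\end{proof}

\section{Preliminaries: the Ising model}\label{sec:ising}

This section states the results that we cite and draws two direct consequences. Constants $c,C$ may depend on $d$ and on parameters that are held fixed, but never on the scale $R$.

\subsection{Known inequalities}

Let $G(x)=\E[\sigma_0\sigma_x]$. We also use Ising models with couplings $0\le J_e\le\beta_c$ and a real external field $h$, where $(J,h)$ differs from $(\beta_c,0)$ in finitely many places. These are reweightings of $\mu$ and limits of free-boundary measures, so finite-volume inequalities apply to them. Let $G_J(x,y)$ be the two-point function with $h=0$. It increases with $J$, by Griffiths' inequality.

\begin{enumerate}
\item[(I1)] \emph{Infrared bound} (\cite{FSS}; see also \cite{ADC}). We have $0\le\hat G(k)\le C|k|^{-2}$ on $[-\pi,\pi]^d$, and $G(x)\le C(1+|x|)^{2-d}$.

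\item[(I2)] \emph{Lower bound} \cite{DP}. Call a finite set $S\ni0$ \emph{contracting at $\beta$} if
\[
\beta\sum_{x\in S,\ y\notin S,\ x\sim y}\langle\sigma_0\sigma_x\rangle_{S,\beta}<\tfrac12 ,
\]
with free boundary conditions on $S$. Let $\ell(\beta)$ be the least $\ell\ge1$ for which a contracting set of diameter at most $2\ell$ exists; one has $\ell(\beta_c)=\infty$. There are $c,N>0$ such that $\langle\sigma_0\sigma_x\rangle_\beta\ge c|x|^{2-d}$ whenever $\beta\le\beta_c$ and $N\le|x|\le c\,\ell(\beta)$. In particular $G(x)\asymp(1+|x|)^{2-d}$.

\item[(I3)] \emph{Susceptibility} \cite{Aiz,AG}. For $\beta<\beta_c$, we have $\sum_x\langle\sigma_0\sigma_x\rangle_\beta\le C(\beta_c-\beta)^{-1}$. Together with (I2), this gives $\ell(\beta)\le C(\beta_c-\beta)^{-1/2}$.

\item[(I4)] \emph{Wick's formula up to trees} \cite{New,Aiz}. Let $\mathrm{Wick}(x_1,\dots,x_{2n})$ be the sum over pairings of products of $G$. Then $\mathrm{Wick}(x_1,\dots,x_{2n})-\E[\sigma_{x_1}\cdots\sigma_{x_{2n}}]$ is nonnegative and at most
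\[
C_n\sum_{|I|=4}\mathrm{Wick}\big((x_i)_{i\notin I}\big)\sum_{w\in\Z^d}\prod_{i\in I}G(x_i-w).
\]

\item[(I5)] \emph{FKG and Ding--Song--Sun inequalities} \cite{DSS}. For every field $h$, with arbitrary signs,
\[
0\le\Cov_{J,h}(\sigma_x,\sigma_y)\le G_J(x,y).
\]

\item[(I6)] \emph{Simon--Lieb inequality} \cite{Sim,Lieb,DT}. If $S$ is finite, $x\in S$ and $z\notin S$, then
\[
G_J(x,z)\le\sum_{u\in S,\ v\notin S,\ u\sim v}J_{uv}\,\langle\sigma_x\sigma_u\rangle_{S,J}\,G_J(v,z).
\]
\end{enumerate}

\subsection{Damping and linear statistics}

\begin{lemma}\label{lem:damp}
Suppose that $J_e\le\beta_c-u$ for all edges within distance $w$ of $x$, and that $|z-x|>w$. Then
\[
G_J(x,z)\le Ce^{-c\sqrt u\,w}\max_{|x'-x|\le w}G_J(x',z).
\]
\end{lemma}
\begin{proof}
By (I3) there is a set of diameter at most $Cu^{-1/2}$ that is contracting at $\beta_c-u$. Apply (I6) repeatedly with its translates. By Griffiths' inequality, each step gains a factor $1/2$ as long as we stay within distance $w$ of $x$.
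\end{proof}

For a bounded, compactly supported, Riemann integrable function $g$, put
\[
X^R(g)=R^{-(d+2)/2}\sum_xg(x/R)\,\sigma_x .
\]
Convergence of $X^R$ always means convergence of finite-dimensional distributions.

\begin{lemma}\label{lem:linear}
If $h$ is supported in a ball of radius $s\ge1$, then
\begin{equation}\label{eq:moment}
\Big\|\sum_xh(x)\sigma_x\Big\|_p\le C_p\,s^{(d+2)/2}\|h\|_\infty\qquad(p<\infty).
\end{equation}
Joint moments of the $X^R(g)$ obey Wick's formula up to $O(R^{4-d})$. Every sequence $R\to\infty$ has a subsequence along which $X^R$ converges to a centred stationary Gaussian field. Its covariance kernel $\Gamma$ is invariant under the lattice symmetries and satisfies $\Gamma(z)\asymp|z|^{2-d}$.
\end{lemma}
\begin{proof}
The bound \eqref{eq:moment} follows from (I1), the first inequality in (I4), and the nonnegativity of spin correlations. After normalization, the sum over $w$ in (I4) contributes at most
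\[
CR^{-2(d+2)}\sum_wR^8(1+|w|/R)^{4(2-d)}\le CR^{4-d}.
\]
For the last claim, take $\Gamma$ to be a weak limit of $R^{d-2}G(\lfloor Rz\rfloor)$ and use (I2).
\end{proof}

\section{Noisy measurements of the spins}\label{sec:meas}

In this section we show that distant parts of the critical model communicate only through the macroscopic field. Section \ref{ssec:def} defines the measurement, and Section \ref{ssec:dec} proves that it decouples distant regions. Sections \ref{ssec:reg} and \ref{ssec:suff} reduce it to finitely many block averages.

We write $\Loc(r)$ for the observables that depend only on the spins in $B_{r+1}$. By the Markov property, $T_r$ maps $\Loc(r)$ to itself. Edges are identified with their midpoints.

\subsection{The measurement and the conditional covariance}\label{ssec:def}

For an edge $e=xx'$ put $s_e=\sigma_x+\sigma_{x'}$. A \emph{profile} is a finitely supported function $\bt$ on the edges with values in $[0,\beta_c]$. With independent Brownian motions $b_e$, the \emph{measurement} with profile $\bt$ is
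\[
Y_\bt=\big(\bt_es_e+b_e(\bt_e)\big)_e .
\]
Given $Y_\bt$, the law of the spins is $\mu$ reweighted by $\exp\sum_e(Y_{\bt,e}s_e-\frac12\bt_es_e^2)$. This does not change if the measurements with smaller profiles are also given. Since $s_e^2=2+2\sigma_x\sigma_{x'}$, the conditional law is an Ising model with couplings $\beta_c-\bt$ and some external field.

Put $\Sigma_\bt(e,f)=\Cov(s_e,s_f|Y_\bt)$. By (I5), for every outcome,
\begin{equation}\label{eq:dom}
0\le\Sigma_\bt(e,f)\le\sum_{x\in e,\,z\in f}G_{\beta_c-\bt}(x,z)\le\Sigma_0(e,f)\asymp(1+|e-f|)^{2-d}.
\end{equation}

Let the profile increase along a piecewise linear path $\bt(u)$, $0\le u\le1$, and write $Y_u,\Sigma_u$ for $Y_{\bt(u)},\Sigma_{\bt(u)}$. It\^o's formula gives the usual filtering equation
\begin{equation}\label{eq:filter}
d\,\E[F|Y_u]=\sum_g\Cov(F,s_g|Y_u)\,dw_g,\qquad dw_g=dY_g-\E[s_g|Y_u]\,d\bt_g ,
\end{equation}
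where the $w_g$ are independent Brownian motions with clocks $\bt_g$. Consequently
\begin{equation}\label{eq:ric}
\Sigma_{\bt(0)}(e,f)=\E\Big[\Sigma_{\bt(1)}(e,f)+\int\sum_g\Sigma_u(e,g)\Sigma_u(g,f)\,d\bt_g(u)\,\Big|\,Y_{\bt(0)}\Big].
\end{equation}
So $\E\Sigma_\bt(e,f)$ decreases with $\bt$. Starting from the zero profile and using $d>4$, we also get
\begin{equation}\label{eq:deficit}
\E\big[\Sigma_0(e,f)-\Sigma_\bt(e,f)\big]\le C\|\bt\|_\infty(1+|e-f|)^{4-d}.
\end{equation}

\subsection{Decoupling}\label{ssec:dec}

\begin{prop}\label{prop:mix}
There is $r_0$ such that the following hold for $r\ge r_0$ and $F\in\Loc(r)$.
\begin{enumerate}
\item[(a)] Let $r'\ge8r$, and let $H$ depend only on the spins outside $B_{r'}$. Suppose that the profile of $Y$ equals a constant $t\in[0,\beta_c]$ on all edges with $r\le|e|\le r'$. Then, for every outcome,
\[
|\Cov(F,H|Y)|\le C(r/r')^{(d-2)/2}e^{-c\sqrt t\,r}\,\E[F^2|Y]^{1/2}\,\E[H^2|Y]^{1/2}.
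\]
\item[(b)] For each $p<\infty$ there is $L_p$, independent of $r$, such that $\|T_{L_pr}F\|_p\le2\|F\|_2$.
\end{enumerate}
\end{prop}
\begin{proof}
We work conditionally on $Y$ throughout.

\emph{Step 1: two further measurements.} Put $a=2r$ and $a'=r'/2$. For $b\in\{a,a'\}$ define shrinking layers
\[
\Lambda_b(u)=\big\{e:\big||e|-b\big|\le w_b(u)\big\},\qquad w_b(u)=\tfrac b8\min\{1,(ub^2)^{-1/4}\}.
\]
For $0\le u\le\beta_c-t$, raise the profile at unit speed on $\Lambda_b(u)$. Let $Y^1$ and $Y^2$ be the paths of additional measurements for $b=a$ and $b=a'$. If $r_0$ is large then $w_b(\beta_c)\ge1$, so at the end the couplings vanish on all edges leaving $B_b$.

Given $Y^1$, the observable $F$ is therefore independent of $(Y^2,H)$. Given $Y^2$, the observable $H$ is independent of $Y^1$. Let $\mathbb Q$ be the product of the laws of $Y^1$ and $Y^2$, and let $k$ be the density of their joint law with respect to $\mathbb Q$. Then
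\begin{equation}\label{eq:k}
\E[FH]=\E_{\mathbb Q}\big[k\,\E[F|Y^1]\,\E[H|Y^2]\big].
\end{equation}

\emph{Step 2: a deterministic bound.} Stop the two measurements at times $u$ and $u'$, and let $\Sigma_{u,u'}$ be the conditional covariance. Take $e\in\Lambda_a(u)$ and $f\in\Lambda_{a'}(u')$. If $u\ge2a^{-2}$, then the profile is at least $u/2$ within distance $w_a(u/2)-w_a(u)=ca(ua^2)^{-1/4}$ of $e$. It is also at least $t$ within distance $a/8$ of $e$. The analogous statements hold at $f$. Applying \eqref{eq:dom} and Lemma \ref{lem:damp} at both ends gives
\[
\Sigma_{u,u'}(e,f)\le C(r')^{2-d}\exp\big(-c(ua^2)^{1/4}-c(u'a'^2)^{1/4}-c\sqrt t\,r\big).
\]
Let $q(u,e)$ be the square of the right side, summed over $f\in\Lambda_{a'}(u')$ and integrated over $u'$. Since $\int|\Lambda_b(u)|\,e^{-c(ub^2)^{1/4}}du\le Cb^{d-2}$, we have
\[
\mathcal I:=\int\sum_{e\in\Lambda_a(u)}q(u,e)\,du\le C(r/r')^{d-2}e^{-c\sqrt t\,r}.
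\]

\emph{Step 3: moments of $k$.} Put
\[
v_u(e)=\E[s_e|Y^1_{\le u},Y^2]-\E[s_e|Y^1_{\le u}],\qquad\mathcal E=\int\sum_{e\in\Lambda_a(u)}v_u(e)^2\,du .
\]
By \eqref{eq:filter}, $v_u(e)$ is the final value of a continuous martingale in $u'$. This martingale starts at $0$ and has quadratic variation at most $q(u,e)$. Hence $\E\exp(\theta v_u(e)^2/q(u,e))\le(1-2\theta)^{-1/2}$ for $0\le\theta<1/2$. By Jensen's inequality,
\[
\E e^{\theta\mathcal E}\le(1-2\theta\mathcal I)^{-1/2}\qquad\text{if }0\le2\theta\mathcal I<1.
\]

The drift of $Y^1$ is $\E[s_e|Y^1_{\le u}]$ in its own filtration, and $\E[s_e|Y^1_{\le u},Y^2]$ when $Y^2$ is given. Girsanov's theorem gives $k=\exp(\int v\cdot dw+\frac12\mathcal E)$, where $w$ is a Brownian motion under the joint law. By Cauchy--Schwarz, for $p\ge2$ and $4p^2\mathcal I<1$,
\[
\E_{\mathbb Q}k^p=\E k^{p-1}\le\big(\E e^{(2(p-1)^2+p-1)\mathcal E}\big)^{1/2}\le(1-4p^2\mathcal I)^{-1/4}.
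\]
If $\mathcal I\le1/32$, then $\|k-1\|_{L^2(\mathbb Q)}\le C\sqrt{\mathcal I}$, and \eqref{eq:k} proves (a). Otherwise (a) is trivial. For (b), take the zero profile and choose $r'/r$ so large that $\|k\|_{L^p(\mathbb Q)}\le2$. Then apply H\"older's inequality in \eqref{eq:k} and use duality.
\end{proof}

Combining (a) for the zero profile with (b), we obtain for $p\ge2$, $1\le r\le r'$ and $F\in\Loc(r)$
\begin{equation}\label{eq:maxcorr}
\|T_{r'}(F-\E F)\|_p\le C_p(r/r')^{(d-2)/2}\|F\|_p .
\end{equation}

\subsection{Regularity of the conditional covariance}\label{ssec:reg}

Fix $M>0$ and a finite union $\Dom$ of half-open dyadic cubes in $\R^d$. For $Q\subset\R^d$, let $[Q]$ be the set of edges with midpoint in $RQ$. For small dyadic $\eps$, let $\Pi_\eps$ be the orthogonal projection in $\ell^2([\Dom])$ that averages over each $[Q]$, where $Q\subset\Dom$ runs over the dyadic cubes of side $\eps$. We regard $\Sigma_\bt$ as an operator on $\ell^2([\Dom])$. By \eqref{eq:dom} its norm is at most $C_\Dom R^2$.

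\begin{lemma}\label{lem:reg}
Let $\bt=t\mathbf 1_{[\Dom]}$ with $0\le t\le M/R^2$. Then
\[
\lim_{\eps\to0}\ \limsup_{R\to\infty}\ R^{-2}\,\E\|(1-\Pi_\eps)\Sigma_\bt\|_{\mathrm{op}}=0 .
\]
\end{lemma}
\begin{proof}
Partition $\Dom$ into dyadic cubes of a small side $\delta_0$. Call two edges \emph{far} if their cubes are neither equal nor adjacent. The entries of $\Sigma_\bt$ that are not far form an operator of norm at most $C\delta_0^2R^2$. The far entries are bounded by $b=C(\delta_0R)^{2-d}$.

We claim that, uniformly in $f\in[\Dom]$, the average of
\[
\E\big|\big((1-\Pi_\eps)\Sigma_\bt(\cdot,f)\big)(e)\big|
\]
over the edges $e$ far from $f$ is $o(1)\,b$, as $R\to\infty$ and then $\eps\to0$. The far part then has expected squared Hilbert--Schmidt norm $o(1)\,b^2R^{2d}=o(R^4)$. Letting $\delta_0\to0$ will prove the lemma.

\emph{Step 1: measuring at many small scales.} Take a large integer $N$, put $\alpha=N^{-2/3}$, and choose a dyadic $\delta\le\delta_0$ with $M\delta^2\le\alpha$. Fix a dyadic cube $Q_0\subset\Dom$ of side $\delta$ whose edges are far from $f$, and put $r_i=2^{-i}\delta R$.

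For $j\le N$, consider a dyadic cube $Q\subset Q_0$ of side $2^{-j}\delta$, with ancestors $Q_0\supset\dots\supset Q_j=Q$. Raise the profile from $\bt$ to
\[
\bt^Q=\bt+\sum_{i=0}^j\alpha r_i^{-2}\mathbf 1_{[Q_i]}
\]
by adding the terms in the order $i=0,\dots,j$. During stage $i$ the profile is at most $3\alpha r_i^{-2}$. For $e\in[Q]$, write \eqref{eq:ric} as
\begin{equation}\label{eq:rep}
\Sigma_\bt(e,f)=\E[\Sigma_{\bt^Q}(e,f)|Y_\bt]+(\Sigma_0\pi^Q)(e)-\mathrm{err}^Q(e).
\end{equation}
Here
\[
\pi^Q(g)=\E\Big[\int\Sigma_u(g,f)\,d\bt_g(u)\Big|Y_\bt\Big]\in[0,\,2\alpha r_N^{-2}b],
\]
and $\mathrm{err}^Q(e)$ is the error made in replacing $\Sigma_u(e,g)$ by $\Sigma_0(e,g)$. This error is nonnegative by \eqref{eq:dom}. By \eqref{eq:deficit},
\begin{equation}\label{eq:err}
\E\,\mathrm{err}^Q(e)\le Cb\sum_{i\le j}\alpha^2r_i^{-4}\sum_{g\in[Q_i]}(1+|e-g|)^{4-d}\le CbN\alpha^2=CbN^{-1/3}.
\end{equation}

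\emph{Step 2: the first term of \eqref{eq:rep} is small at some level.} Let $a(Q)$ be the average of $\E\Sigma_{\bt^Q}(g,f)$ over $g\in[Q]$. Take $j=N$ in \eqref{eq:rep}. During stage $i$ we have $\E\Sigma_u(g,f)\ge\E\Sigma_{\bt^{Q_i}}(g,f)$. Also $\Sigma_0(e,g)\ge cr_i^{2-d}$ for $e,g\in[Q_i]$. So stage $i$ contributes at least $c\alpha\,a(Q_i)$ to $\E(\Sigma_0\pi^Q)(e)$, and
\[
c\alpha\sum_{i=0}^Na(Q_i)\le b+CbN^{-1/3}.
\]
Average this over the choice of $Q_N$. We find a level $j\le N$ at which the average of $a(Q)$ over the cubes of that level is at most $Cb/(N\alpha)=CbN^{-1/3}$.

\emph{Step 3: the second term of \eqref{eq:rep} varies slowly.} Use \eqref{eq:rep} on each cube $Q$ of that level, with $\eps\le2^{-N}\delta$. For $e=xx'$ we have $(\Sigma_0\pi^Q)(e)=v(x)+v(x')$, where $v=G*\tilde\pi$ and $\tilde\pi(x)=\sum_{g\ni x}\pi^Q(g)$. By (I1),
\[
\|\nabla v\|_{\ell^2}^2\le C\langle\tilde\pi,G*\tilde\pi\rangle\le CR^2\|\pi^Q\|_{\ell^2}^2\le C_{N,\delta}\,b^2R^{d-2}.
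\]
By the Poincar\'e inequality on cubes of side $\eps R$, the average of $|(1-\Pi_\eps)\Sigma_0\pi^Q|$ over $[Q]$ is at most $C_{N,\delta}\,\eps b$.

The operator $1-\Pi_\eps$ has norm at most $2$ on $\ell^1([Q])$. With Step 2 and \eqref{eq:err}, the average in the claim is thus at most $(CN^{-1/3}+C_{N,\delta}\eps)\,b$. Since $N$ is arbitrary, the claim follows.
\end{proof}

\subsection{Block averages suffice}\label{ssec:suff}

Let $Y$ have profile $t\mathbf 1_{[\Dom]}$ with $t=M/R^2$. Its block averages at scale $\eps$, normalized to have unit noise variance, form a vector
\begin{equation}\label{eq:Z}
Z=S+\xi,\qquad S_Q=\sqrt{t/|[Q]|}\sum_{e\in[Q]}s_e=2\sqrt{dM/|Q|}\,X^R(\mathbf 1_Q)+o(1).
\end{equation}
Here $\xi$ is a standard Gaussian vector independent of the spins, and the error tends to $0$ in $L^2$ by (I1). The dimension of $Z$ does not depend on $R$.

\begin{prop}\label{prop:suff}
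Let $\eta>0$. For every sufficiently small $\eps$ and all $R\ge R(\eps)$, every function $F$ of the spins with $\|F\|_4\le1$ satisfies
\[
\big\|\E[F|Y]-\E[F|Z]\big\|_2\le\eta .
\]
\end{prop}
\begin{proof}
By truncation and scaling, it is enough to treat $|F|\le1$. Choose $K$, independently of $R$, such that $\tau=t/K$ satisfies $\tau C_\Dom R^2\le1/2$. Let $Y_k$ be the measurement with profile $k\tau\mathbf 1_{[\Dom]}$.

We prove the following by induction on $k\le K$. For each $\eta>0$ there is $\eps$ such that, for large $R$ and all $|F|\le1$,
\begin{equation}\label{eq:L1}
\|\E[F|Y_k]\|_1\le\|\E[F|\Pi_\eps Y_k]\|_1+\eta .
\end{equation}
This inequality persists when $\eps$ is decreased, and it is trivial for $k=0$.

Put $V=Y_k-Y_{k-1}$. Given $Y_{k-1}$, the negative logarithm of the density of $V$ has Hessian $\tau^{-1}-\Sigma$, where $\Sigma=\Cov(s,s|Y_k)$. This Hessian is at least $(2\tau)^{-1}$ everywhere, and the same holds on each affine subspace on which $\Pi_{\eps'}V$ is fixed. The gradient of $\E[F|Y_k]$ with respect to $V$ is $\Cov(F,s|Y_k)$. By Cauchy--Schwarz,
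\[
|(1-\Pi_{\eps'})\Cov(F,s|Y_k)|^2\le\|(1-\Pi_{\eps'})\Sigma\|_{\mathrm{op}}.
\]
The Brascamp--Lieb inequality \cite{BL} on those affine subspaces therefore gives
\[
\big\|\E[F|Y_k]-\E[F|Y_{k-1},\Pi_{\eps'}V]\big\|_2^2\le2\tau\,\E\|(1-\Pi_{\eps'})\Sigma\|_{\mathrm{op}}.
\]
By Lemma \ref{lem:reg}, we can fix $\eps'$ so that the right side is at most $\eta^2/4$ for large $R$.

Normalize $\Pi_{\eps'}V$ as $Z'=S'+\xi'$, as in \eqref{eq:Z}, and let $\mathsf n$ be the density of $\xi'$. If $\mathcal A$ is generated by $Y_{k-1}$ or by $\Pi_\eps Y_{k-1}$, then
\[
\|\E[F|\mathcal A,Z']\|_1=\int\big\|\E[F\,\mathsf n(z-S')|\mathcal A]\big\|_1\,dz .
\]
The vectors $Z'$ are tight in $R$, so the integral outside a large ball is uniformly small. Inside that ball, apply the induction hypothesis to the functions $F\,\mathsf n(z-S')$, which are bounded by $1$. For small $\eps\le\eps'$ we obtain
\[
\|\E[F|Y_{k-1},Z']\|_1\le\|\E[F|\Pi_\eps Y_{k-1},Z']\|_1+\eta/2 .
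\]
The norm on the right can only increase if we condition on $(\Pi_\eps Y_{k-1},\Pi_\eps V)$ instead. The sum $\Pi_\eps Y_k$ is a sufficient statistic for this pair. This proves \eqref{eq:L1}.

Finally, apply \eqref{eq:L1} with $k=K$ to $(F-a)/2$ and integrate over $a\in[-1,1]$. Since $\int_{-1}^1|x-a|\,da=1+x^2$ for $|x|\le1$, we get $\|\E[F|Y]\|_2^2\le\|\E[F|Z]\|_2^2+4\eta$. As $Z$ is a function of $Y$, this proves the proposition.
\end{proof}

Conditioning on $Z$ behaves well under convergence in law. Suppose that $F_R,H_R$ are functions of the spins, bounded in $L^4$, and that $(F_R,H_R,S)$ converges in law. Then
\begin{equation}\label{eq:conv}
\E\big[\E[F_R|Z]\,\E[H_R|Z]\big]\ \text{ converges to the same expression for the limit,}
\end{equation}
where in the limit $\xi$ is again independent of the other variables. Indeed,
\[
\E[F_R|Z=z]=\frac{\E[F_R\,\mathsf n(z-S)]}{\E[\mathsf n(z-S)]}.
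\]
Numerator and denominator converge for each $z$, and the products in \eqref{eq:conv} are bounded in $L^2$.

\section{The filtration of local fields}\label{sec:filt}

We first identify the limit of the spin field and of the operators $T_R$. We then iterate over scales and determine the codimension of $\Loc_\gamma$.

\subsection{The limit of the spin field}

\begin{prop}\label{prop:gff}
There are numbers $A_R\asymp1$ such that $\varphi^R:=A_R^{-1/2}X^R$ converges to $\varphi$ as $R\to\infty$.
\end{prop}
\begin{proof}
Let $X$ be a subsequential limit, with covariance $\Gamma$ as in Lemma \ref{lem:linear}. Since $\Gamma\in L^1+L^2$, its Fourier transform $\hat\Gamma$ is a nonnegative function. Fix $M$ and put $m=4dM$. In the limit, $Z$ consists of the block averages on $\Dom$ of $\sqrt m\,X$ plus white noise.

Consider $\E\,\Cov(X^R(g),X^R(g')|Y)$. By Proposition \ref{prop:suff} and \eqref{eq:conv}, it converges to the conditional covariance of $X(g),X(g')$ given this noisy field on $\Dom$. As $\Dom$ increases to $\R^d$, the latter converges to a stationary covariance $K_M$ with
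\[
\hat K_M=\hat\Gamma/(1+m\hat\Gamma).
\]
By (I5) and Lemma \ref{lem:damp},
\[
0\le K_M(z)\le C|z|^{2-d}e^{-c\sqrt M|z|}.
\]

Thus $\hat K_M$ is real-analytic, so $\hat\Gamma>0$ almost everywhere. By the lattice symmetries and Taylor's formula,
\[
\hat K_M(k)=p_M-q_M|k|^2+O(|k|^4M^{-3}).
\]
On the other hand,
\[
m^2\big(m^{-1}-\hat K_M(k)\big)=\frac m{1+m\hat\Gamma(k)}\longrightarrow\frac1{\hat\Gamma(k)}\qquad(M\to\infty).
\]
Hence $1/\hat\Gamma(k)=a+b|k|^2$ almost everywhere, with $a,b\ge0$. Since $\Gamma$ is positive and not integrable, $\hat\Gamma$ is unbounded, and so $a=0$. Thus $X$ is a multiple of $\varphi$. We may take $A_R=\Var X^R(\rho)/\Var\varphi(\rho)$.
\end{proof}

The rest of this section holds for any $A_R$ with the property in Proposition \ref{prop:gff}. The identity $X^{LR}(g)=L^{-(d+2)/2}X^R(g(\cdot/L))$ shows that $A_{LR}/A_R\to1$ for fixed $L$. Define the lattice observables
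\[
\Op^R_\Phi=\Op_\Phi(\varphi^R)\in\Loc(R/16).
\]
By \eqref{eq:moment}, they are bounded in every $L^p$ uniformly in $R$. The map $\Phi\mapsto\Op^R_\Phi$ respects the spin flip and the lattice symmetries.

\subsection{The limit of conditional expectations}

\begin{lemma}\label{lem:limit}
Let $F_R\in\Loc(rR)$ be bounded in $L^4$. Suppose that $(F_R,\varphi^R)$ converges in law to $(\tilde F,\varphi)$ along a sequence $R\to\infty$. Then, along this sequence:
\begin{enumerate}
\item[(a)] $\limsup\|T_{8rR}F_R\|_2\le\|\E[\tilde F|\Out_{r/2}]\|_2$;
\item[(b)] $\liminf\|T_{rR}F_R\|_2\ge\|\E[\tilde F|\Out_r]\|_2$;
\item[(c)] there is $f\in L^2(\In_{9r})$ with $\|f\|_2\le\|\tilde F\|_2$ and $\E[\tilde F|\Out_{8r}]=\E[f|\Out_{8r}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) follows by testing against bounded continuous functions of finitely many $\varphi^R(g)$, with $g$ supported in $\{|z|>r\}$.

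For (a) and (c) we may assume that $A_R$ converges. Choose $\Dom$ with
\[
\{r\le|z|\le8r\}\subset\Dom\subset\{r/2<|z|<9r\}.
\]
Given $\eta>0$, first choose $M$ large and apply Proposition \ref{prop:mix}(a). Then choose $\eps$ small and apply Proposition \ref{prop:suff}. For large $R$ and every function $H$ of the spins outside $B_{8rR}$, this gives
\begin{equation}\label{eq:replace}
\big|\E[F_RH]-\E\big[\E[F_R|Z]\,H\big]\big|\le\eta\|H\|_2 .
\end{equation}
Hence $\|T_{8rR}F_R\|_2\le\|\E[F_R|Z]\|_2+\eta$. By \eqref{eq:conv}, the norm on the right converges to $\|\E[\tilde F|Z]\|_2$. In the limit, $Z$ is an $\Out_{r/2}$-measurable vector plus independent noise. This proves (a).

For (c), let $H$ be a bounded continuous function of finitely many $\varphi^R(g)$, with $g$ supported in $\{|z|>8r\}$. Pass to the limit in \eqref{eq:replace}, using \eqref{eq:conv}. The function $f_\eta=\E[\,\E[\tilde F|Z]\,|\varphi]$ is $\In_{9r}$-measurable and has norm at most $\|\tilde F\|_2$. It satisfies $\|\E[\tilde F-f_\eta|\Out_{8r}]\|_2\le\eta$. Take for $f$ a weak limit point as $\eta\to0$.
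\end{proof}

Fix $\gamma>0$ with $\gamma\notin\hN$. Lemmas \ref{lem:limit}(b) and \ref{lem:radial}(a) give $c_1>0$ such that, for large $R$,
\begin{equation}\label{eq:nondeg}
\|T_R\Op^R_\Phi\|_2\ge c_1|\Phi|\qquad(\Phi\in\Fock_{<\gamma}).
\end{equation}
Lemma \ref{lem:limit}(a) with $r=L/8$, together with Lemma \ref{lem:eom}, gives for each fixed $L\ge1$
\begin{equation}\label{eq:omega}
\omega(R):=\sup_{\Phi\in\Fock_{<\gamma},\ |\Phi|\le1}\big\|T_{LR}\big(\Op^R_\Phi-\Op^{LR}_{L^{-\sD}\Phi}\big)\big\|_2\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:step}
Let $\gamma<\kappa<\gamma^+$. There are $C_1$ and $L\ge2$ such that the following holds for all large $R$. For each $F\in\Loc(R)$ there is $\Psi\in\Fock_{<\gamma}$ with
\[
|\Psi|\le C_1\|F\|_2,\qquad\|T_{LR}(F-\Op^R_\Psi)\|_2\le L^{-\kappa}\|F\|_2 .
\]
\end{lemma}
\begin{proof}
Let $L_4$ be as in Proposition \ref{prop:mix}(b). Let $C_1$ be the constant of Lemma \ref{lem:radial}(b) for $r=9L_4$. Choose $L$ so large that $(144L_4/L)^{\gamma^+}<L^{-\kappa}$.

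Suppose that the claim fails along a sequence $R\to\infty$, for observables $F_R$ with $\|F_R\|_2=1$. The observables $F'_R=T_{L_4R}F_R$ are bounded in $L^4$. Along a subsequence, $(F'_R,\varphi^R)$ converges in law to some $(\tilde F,\varphi)$. Lemma \ref{lem:limit}(c) with $r=L_4$ and Lemma \ref{lem:radial}(b) give $\Psi$ with $|\Psi|\le C_1$ and
\[
\|\E[\tilde F-\Op_\Psi|\Out_{L/16}]\|_2\le(144L_4/L)^{\gamma^+}.
\]
Now apply Lemma \ref{lem:limit}(a) with $r=L/8$ to $F'_R-\Op^R_\Psi$. Since $T_{LR}F'_R=T_{LR}F_R$, this is a contradiction.
\end{proof}

\subsection{Iteration over scales}

Keep the notation of Lemma \ref{lem:step}, and put $R_n=L^nR_0$ with $R_0$ large. For $F\in\Loc(R_0)$ we construct decompositions
\begin{equation}\label{eq:dec}
T_{R_n}F=T_{R_n}\Op^{R_n}_{\Phi_n}+\mathcal R_n,\qquad\Phi_n\in\Fock_{<\gamma},\quad\mathcal R_n\in\Loc(R_n),
\end{equation}
starting from any choice of $\Phi_0$. Given step $n$, apply Lemma \ref{lem:step} to $\mathcal R_n$ to obtain $\Psi_n$, and set $\Phi_{n+1}=L^{-\sD}(\Phi_n+\Psi_n)$. With $\varrho_n=\|\mathcal R_n\|_2$ and $\omega_n=(1+C_1)\omega(R_n)$, we have
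\begin{equation}\label{eq:rec}
|\Phi_{n+1}-L^{-\sD}\Phi_n|\le C_1\varrho_n,\qquad\varrho_{n+1}\le L^{-\kappa}\varrho_n+\omega_n(|\Phi_n|+\varrho_n).
\end{equation}

\begin{prop}\label{prop:codim}
Let $\gamma>0$ with $\gamma\notin\hN$. For large $R$, the map $\Phi\mapsto\Op^R_\Phi+\Loc_\gamma$ is an isomorphism from $\Fock_{<\gamma}$ onto $\Loc/\Loc_\gamma$.
\end{prop}
\begin{proof}
Let $D$ be the largest element of $\hN$ below $\gamma$. Choose $\eta\in(0,c_1)$ such that $\theta:=L^{-D}-C_1\eta>L^{-\gamma}$. By \eqref{eq:omega}, for large $R_0$ we have $\omega_n(1+1/\eta)\le L^{-\gamma}-L^{-\kappa}$ for all $n$. Consider the condition
\begin{equation}\label{eq:cone}
\varrho_n<\eta|\Phi_n| .
\end{equation}

Suppose that \eqref{eq:cone} holds at step $n$. Then \eqref{eq:rec} gives $|\Phi_{n+1}|\ge\theta|\Phi_n|$ and $\varrho_{n+1}\le\eta L^{-\gamma}|\Phi_n|$. So \eqref{eq:cone} holds at all later steps. By \eqref{eq:nondeg}, $\|T_{R_m}F\|_2\ge(c_1-\eta)|\Phi_m|\ge c\theta^m$ for $m\ge n$, and hence $F\notin\Loc_\gamma$. This applies to $F=\Op^{R_0}_\Phi$ with $\Phi\neq0$, taking $\Phi_0=\Phi$ and $\mathcal R_0=0$. The map is therefore injective.

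If instead \eqref{eq:cone} fails at step $n$, then $\varrho_{n+1}\le L^{-\gamma}\varrho_n$ and $\|T_{R_n}F\|_2\le C\varrho_n$.

Let $\mathcal V\subset\Loc$ be a subspace of dimension $1+\dim\Fock_{<\gamma}$, and take $R_0$ so large that $\mathcal V\subset\Loc(R_0)$. For each $n$, choose $F^{(n)}\in\mathcal V$ of norm one such that $T_{R_n}F^{(n)}$ is orthogonal to all $T_{R_n}\Op^{R_n}_\Phi$ with $\Phi\in\Fock_{<\gamma}$. Run the construction for $F^{(n)}$ from $\Phi_0=0$.

Orthogonality and \eqref{eq:nondeg} give $\varrho_n\ge c_1|\Phi_n|$. So \eqref{eq:cone} fails at step $n$, and hence at all earlier steps. Therefore
\[
\|T_{R_m}F^{(n)}\|_2\le CL^{-\gamma m}\qquad(m\le n).
\]
A limit point of the $F^{(n)}$ obeys this bound for all $m$. Since $\|T_RF\|_2$ decreases with $R$, that limit point is a nonzero element of $\mathcal V\cap\Loc_\gamma$. Thus $\Loc_\gamma$ has codimension at most $\dim\Fock_{<\gamma}$.
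\end{proof}

\section{Local fields of all dimensions}\label{sec:main}

We now derive an equation of motion from Proposition \ref{prop:codim}. It gives a rate in \eqref{eq:omega}, and with that rate we prove the first main result.

\subsection{The lattice Laplacian of the spin}

Put $W_x=\sum_{y\sim x}(\sigma_x-\sigma_y)$.

\begin{prop}\label{prop:W}
For every $p<\infty$ we have $\|T_RW_0\|_p=O(R^{-(d+2)/2-2/3})$. The series $A=\sum_x\E[W_0\sigma_x]$ converges to a positive number, and
\begin{equation}\label{eq:twopoint}
G(x)=A\,\Gr(x)+O(|x|^{2-d-2/3}).
\end{equation}
\end{prop}
\begin{proof}
Let $\gamma=(d+2)/2+2/3$. We determine the fields in $\Fock_{<\gamma}$ that are odd under the spin flip and invariant under the lattice symmetries. Since $d\ge5$, a product of three generators has dimension at least $3(d-2)/2>\gamma$. So only the generators in $\mathcal H_0,\mathcal H_1,\mathcal H_2$ can occur. There is no invariant linear form, and the invariant quadratic form $|z|^2$ is not harmonic. The fields in question are therefore the multiples of $\varphi$.

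The isomorphism of Proposition \ref{prop:codim} respects the symmetries. Both $\sigma_0$ and $W_0$ are odd and invariant. Hence a nontrivial combination $a\sigma_0+bW_0$ belongs to $\Loc_\gamma$.

Condition on the spins outside the balls of radius $|x|/3$ around $0$ and $x$, and apply \eqref{eq:maxcorr} to $\sigma_x$. With $\Delta$ denoting the lattice Laplacian, this gives
\begin{equation}\label{eq:lap}
|aG(x)-b\Delta G(x)|\le C|x|^{-d-2/3}.
\end{equation}
Sum against $f(x/R)$, where $f\ge0$ is a nonzero smooth function supported in an annulus. The sum of $G$ is of order $R^2$, while the sum of $\Delta G$ is $O(1)$ by summation by parts. So $a=0$, and $W_0\in\Loc_\gamma$. The $L^p$ bound follows from Proposition \ref{prop:mix}(b).

By \eqref{eq:lap}, the function $\E[W_0\sigma_x]=-\Delta G(x)$ is $O(|x|^{-d-2/3})$. As $G$ tends to zero at infinity, it is the convolution of $-\Delta G$ with the lattice Green function, which equals $\Gr(x)+O(|x|^{-d})$. This gives \eqref{eq:twopoint}, and $A>0$ by (I2).
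\end{proof}

By \eqref{eq:twopoint}, we may take $A_R=A$ in Proposition \ref{prop:gff}. We do so from now on.

\subsection{The equation of motion}

\begin{lemma}\label{lem:SD}
Let $L\ge1$, let $f,g_1,\dots,g_n$ be smooth and supported in $\{|z|<L/16\}$, and let $U=P(\varphi(g_1),\dots,\varphi(g_n))$ be a polynomial. For every $p<\infty$,
\[
\big\|T_{LR}\big[(\mathcal N_fU)(\varphi^R)\big]\big\|_p\le CR^{-2/3}.
\]
The constant is uniform when $L$, the degree and coefficients of $P$, and the $C^4$ norms of the test functions are bounded.
\end{lemma}
\begin{proof}
Write $T=T_{LR}$, $\nu=(d+2)/2$ and $\mathbf X=(\varphi^R(g_i))_i$. All error terms below are measured in $L^p$, for every $p<\infty$. We claim that, uniformly for $|x|<LR/16$,
\begin{equation}\label{eq:point}
T[W_xP(\mathbf X)]=\sqrt A\,R^{-\nu}\sum_ig_i(x/R)\,T[\partial_iP(\mathbf X)]+O(R^{-\nu-2/3}).
\end{equation}
Summation by parts and \eqref{eq:moment} give
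\[
\varphi^R(-\Delta f)=A^{-1/2}R^{2-\nu}\sum_xf(x/R)W_x+O(R^{-2}).
\]
Since $2-2\nu=-d$, summing \eqref{eq:point} against $f(x/R)$ proves the lemma.

To prove \eqref{eq:point}, let $B^j$ be the ball of radius $2^j$ around $x$, and choose $J$ with $R/4\le2^J<R/2$. Put $V_0=W_x$. For $j\ge1$, let $V_j$ be the conditional expectation of $W_x$ given the spins outside $B^j$. By Proposition \ref{prop:W}, $V_j=O(2^{-j(\nu+2/3)})$. We have
\[
T[W_xP(\mathbf X)]=\sum_{j<J}T[(V_j-V_{j+1})P(\mathbf X)]+T[V_JP(\mathbf X)],
\]
and the last term is $O(R^{-\nu-2/3})$.

Fix $j<J$ and put $h=2^j/R$. Let $\mathbf X^{(s)}$ be the part of $\mathbf X$ coming from the spins at distance at least $s$ from $x$. Let $m_j=\sum_{y\in B^j}\sigma_y$. By \eqref{eq:moment},
\[
\mathbf X_i-\mathbf X_i^{(2^{j+1})}=A^{-1/2}R^{-\nu}g_i(x/R)\,m_{j+1}+O(h^{\nu+1})=O(h^\nu).
\]
Expand $P(\mathbf X)$ to first order around $\mathbf X^{(2^{j+1})}$. The term of order zero contributes nothing, because $V_j-V_{j+1}$ has conditional mean zero given the spins outside $B^{j+1}$. Hence the $j$-th term of the sum equals
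\[
A^{-1/2}R^{-\nu}\sum_ig_i(x/R)\,T\big[\Xi_j\,\partial_iP(\mathbf X^{(2^{j+1})})\big]+O(R^{-\nu}2^{-2j/3}h),
\]
where
\[
\Xi_j=(V_j-V_{j+1})\,m_{j+1}=O(2^{-2j/3}).
\]

Next we replace $\Xi_j$ by its mean. Let $s=\sqrt{2^{j+1}2^J}$. Replacing $\mathbf X^{(2^{j+1})}$ or $\mathbf X$ by $\mathbf X^{(s)}$ changes $\partial_iP$ by $O(h^{\nu/2})$. By \eqref{eq:maxcorr}, the conditional expectation of $\Xi_j-\E\Xi_j$ given the spins at distance at least $s$ from $x$ is $O(2^{-2j/3}h^{(d-2)/4})$. Both exponents of $h$ are at least $3/4$. Thus
\[
T\big[\Xi_j\,\partial_iP(\mathbf X^{(2^{j+1})})\big]=\E[\Xi_j]\,T[\partial_iP(\mathbf X)]+O(2^{-2j/3}h^{3/4}).
\]
The errors $2^{-2j/3}(2^j/R)^{3/4}$ sum to $O(R^{-2/3})$.

Finally, $V_j-V_{j+1}$ is orthogonal to the spins outside $B^{j+1}$. Therefore
\[
\sum_{j<J}\E\Xi_j=\E[(W_x-V_J)\,m_J]=A+O(R^{-2/3}),
\]
which proves \eqref{eq:point}.
\end{proof}

Together with Lemma \ref{lem:eom}, this gives
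\begin{equation}\label{eq:rate}
\big\|T_{LR}\big(\Op^R_\Phi-\Op^{LR}_{L^{-\sD}\Phi}\big)\big\|_p=O(R^{-2/3})
\end{equation}
for each $\Phi$ and each $p<\infty$, uniformly for $L$ in bounded subsets of $[1,\infty)$.

\subsection{Local fields form a Fock space}

\begin{thm}\label{thm:A}
Let $d\ge5$ and $D\in\hN$. For every $F\in\Loc_D$ there is a unique $\Phi=\Lead_D(F)\in\Fock_D$ such that
\begin{equation}\label{eq:A}
\big\|T_R\big(F-R^{-D}\Op^R_\Phi\big)\big\|_p=O(R^{-D-1/2})\qquad\text{for every }p<\infty .
\end{equation}
The map $\Lead_D\colon\Loc_D\to\Fock_D$ is linear and surjective, and its kernel is $\Loc_{D+1/2}$. It respects the spin flip and the lattice symmetries fixing the origin.
\end{thm}
\begin{proof}
Construct the decompositions \eqref{eq:dec} with $\gamma=D+3/4$. By \eqref{eq:rate}, we now have $\omega_n\le CR_n^{-2/3}$. Since $F\in\Loc_D$, \eqref{eq:nondeg} gives $|\Phi_n|\le C(R_n^{-D}+\varrho_n)$. So \eqref{eq:rec} yields
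\[
\varrho_{n+1}\le(L^{-\kappa}+C\omega_n)\varrho_n+CR_n^{-D-2/3}.
\]
As $\kappa>D+2/3$, it follows that $\varrho_n=O(R_n^{-D-2/3})$. In turn,
\[
|\Phi_n|=O(R_n^{-D}),\qquad\Phi_{n+1}=L^{-\sD}\Phi_n+O(R_n^{-D-2/3}).
\]

Let $\Phi_n^{(D')}$ be the component of dimension $D'$, where $D'\le D+1/2$. The sequence $R_n^{D'}\Phi_n^{(D')}$ has increments $O(R_n^{D'-D-2/3})$, so it converges at this rate. Its limit vanishes when $D'<D$, because $|\Phi_n|=O(R_n^{-D})$. Let $\Phi$ be the limit for $D'=D$. Then
\[
\Phi_n=R_n^{-D}\Phi+O(R_n^{-D-1/2}).
\]
This proves \eqref{eq:A} for $p=2$ and $R=R_n$.

For general $p$ and $R$, choose $n$ with $L_pR_n\le R<L_pR_{n+1}$. By Proposition \ref{prop:mix}(b), $T_R(F-R_n^{-D}\Op^{R_n}_\Phi)$ is $O(R^{-D-1/2})$ in $L^p$. By \eqref{eq:rate}, we may replace $R_n$ by $R$ in this expression. This proves \eqref{eq:A}.

Uniqueness follows from \eqref{eq:nondeg}. It implies linearity and compatibility with the symmetries. Likewise, \eqref{eq:A} and \eqref{eq:nondeg} show that $\Phi=0$ if $F\in\Loc_{D+1/4}$, and that $F\in\Loc_{D+1/2}$ if $\Phi=0$. So the kernel is $\Loc_{D+1/2}=\Loc_{D+1/4}$.

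By Proposition \ref{prop:codim}, this kernel has codimension $\sum_{D'\le D}\dim\Fock_{D'}$ in $\Loc$. As this holds for every $D\in\hN$, we get $\dim(\Loc_D/\Loc_{D+1/2})=\dim\Fock_D$. Hence $\Lead_D$ is surjective.
\end{proof}

\section{Scaling limits of local field correlations}\label{sec:corr}

Theorem \ref{thm:A} allows us to replace each observable by a polynomial in the macroscopic field. This gives the second main result, which we then apply to the spin and the energy.

\subsection{Renormalized correlations}

\begin{thm}\label{thm:B}
Let $d\ge5$. For $j=1,\dots,n$, let $F_j\in\Loc_{D_j}$ with $D_j\in\hN$, and put $\Phi_j=\Lead_{D_j}(F_j)$. Fix $K\ge1$. Uniformly over lattice points with $R\le|x_i-x_j|\le KR$ for $i\ne j$,
\[
R^{\sum_jD_j}\,\E\Big[\prod_jF_j(x_j)\Big]=\Big\langle\prod_j\Phi_j(x_j/R)\Big\rangle+O(R^{-1/2}).
\]
\end{thm}
\begin{proof}
Put $r=R/3$. The balls of radius $r$ around the $x_j$ are conditionally independent given the spins outside them. So each $F_j(x_j)$ may be replaced by $(T_rF_j)(x_j)$. By \eqref{eq:A} and H\"older's inequality, we may then replace $T_rF_j$ by $r^{-D_j}T_r\Op^r_{\Phi_j}$, with total error $O(R^{-\sum D_j-1/2})$. Removing the conditional expectations again, we obtain
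\[
r^{\sum D_j}\,\E\Big[\prod_jF_j(x_j)\Big]=\E\Big[\prod_j\Op^r_{\Phi_j}(x_j)\Big]+O(R^{-1/2}).
\]

The right side involves moments of finitely many variables $\varphi^r(g(\cdot-x_j/r))$ with smooth $g$. By Lemma \ref{lem:linear}, these moments obey Wick's formula up to $O(R^{-1})$. By \eqref{eq:twopoint}, the covariances agree with those of $\varphi$ up to $O(R^{-2/3})$. The theorem now follows from \eqref{eq:cft} and the homogeneity of the CFT correlations.
\end{proof}

\subsection{The spin and the energy}

The constant term is $\Lead_0(F)=\E F$. The spin lies in $\Loc_{(d-2)/2}$ by \eqref{eq:maxcorr}, and its leading term is $\sqrt A\,\varphi$. To see this, multiply \eqref{eq:A} by $\varphi^R(g)$, with $g\ge0$ supported outside the unit ball, take expectations and use \eqref{eq:twopoint}.

\begin{coro}\label{cor:energy}
For an edge $e=xx'$ let $\epsilon_e=\sigma_x\sigma_{x'}$. There is $c_\epsilon>0$ such that $\epsilon_e-\E\epsilon_e$ belongs to $\Loc_{d-2}$ and has leading term $c_\epsilon\varphi^2$. In particular,
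\[
\Cov(\epsilon_e,\epsilon_{e+x})=2c_\epsilon^2\,\Gr(x)^2\big(1+O(|x|^{-1/2})\big).
\]
\end{coro}
\begin{proof}
The even fields of dimension at most $d-2$ are spanned by $1$ and $\varphi^2$. By Theorem \ref{thm:A}, every even $F\in\Loc$ satisfies $F-\E F\in\Loc_{d-2}$, with leading term $c(F)\varphi^2$, and the linear functional $c$ is not identically zero. By Theorem \ref{thm:B},
\[
c(F)=\lim_{|x|\to\infty}\frac{\Cov(F,\sigma_x\sigma_{-x})}{2A\,\Gr(x)^2}.
\]
The same limit is obtained if both spins are shifted by a fixed vector. Thus $c$ is invariant under translations as well as lattice symmetries, and $c_\epsilon=c(\epsilon_e)$ does not depend on $e$.

For a finite set $I$ of edges, put $F_I=\prod_{e\in I}\frac12(1+\epsilon_e)$. These functions span the even observables. In the Edwards--Sokal coupling \cite{Gri}, with $q=1-e^{-2\beta_c}$,
\[
q^{|I|}\Cov(F_I,\sigma_x\sigma_{-x})=\Cov\big(\mathbf 1_{\text{all edges of $I$ open}},\ \mathbf 1_{x\leftrightarrow-x}\big).
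\]
The first indicator on the right is increasing. So is the number of open edges in $I$ minus this indicator. The FKG inequality for the random-cluster measure therefore gives
\[
0\le q^{|I|}c(F_I)\le\tfrac12\,q\,|I|\,c_\epsilon .
\]
Since $c$ is not identically zero, $c_\epsilon>0$. The asymptotics follow from Theorem \ref{thm:B}.
\end{proof}

\end{document}
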